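\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\defi}[1]{{\bf\upshape\sffamily #1}}
\newcommand{\kk}{\mathbf k}
\newcommand{\PP}{\mathbf P}
\newcommand{\GG}{\mathbf G}
\newcommand{\FF}{\mathbf F}
\newcommand{\bS}{\mathbb S}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathcal Q}
\newcommand{\oo}{\otimes}
\newcommand{\bw}{{\textstyle\bigwedge}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\up}[1]{\lceil #1\rceil_p}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
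\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Gonality and Koszul modules in positive characteristic]{The effective gonality theorem and Koszul modules\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal form, in every characteristic $p>0$, of two vanishing theorems for syzygies. Write $\up{m}$ for the least integer $\geq m$ with a single nonzero digit in base $p$. On any curve of genus $g$ and gonality $k\geq 3$, we prove that a general line bundle of degree at least $g+k-1+\up{k-2}$ satisfies the Green--Lazarsfeld gonality conjecture. The bound is attained for all $k$ and $p$, by every such curve of genus $2k-3$. We also prove that finite length Koszul modules in $n$ variables vanish from degree $\up{n-2}-1$ on, and no earlier when there are $2n-3$ relations. This sharpens theorems of Aprodu--Farkas--Papadima--Raicu--Weyman and of Raicu--VandeBogert. The proofs use Koszul complexes on Grassmann bundles of pencils, and the trace of Frobenius supplies the syzygies that are special to characteristic $p$.
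\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We study two questions about the onset of vanishing for syzygies over a field of characteristic $p>0$.

\begin{problem}\label{pb:gon}
How large must the degree of a general line bundle on a curve be, in order for its linear syzygies to detect the gonality of the curve?
\end{problem}

\begin{problem}\label{pb:kos}
Find the degree from which on all finite length Koszul modules in $n$ variables vanish.
\end{problem}

\noindent Green and Lazarsfeld asked for an effective bound when they formulated the gonality conjecture \cite{GL}. Over $\mathbb C$ the conjecture was proved by Ein and Lazarsfeld \cite{EL}, and Niu and Park \cite{NP} found the sharp bound that is valid for \emph{all} line bundles. For a \emph{general} line bundle on a complex curve of genus $g$ and gonality $k$, \cite[Theorem~1.3]{NP} shows that degree $2g+k-3$ suffices. Problem~\ref{pb:kos} goes back to Papadima and Suciu \cite{PS}. Its answer is $n-3$ in characteristic zero and for $p\geq n-2$ \cite{AFPRW1,AFPRW2}, a fact that underlies the proof of the generic Green conjecture in \cite{AFPRW1}. For arbitrary $p$, Raicu and VandeBogert proved vanishing from degree $2n-7$ on, and showed that this bound is attained exactly when $n-3$ is a power of $p$ \cite[Theorem~7.1]{RV}.

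We solve Problem~\ref{pb:kos} for all $n$ and $p$. For Problem~\ref{pb:gon} we show that the degree needs to exceed the genus only by a constant depending on $k$ and $p$, and we determine the best such constant. The same arithmetic function appears in both answers.

\smallskip

\noindent{\bf The main objects.} Let $\kk$ be an algebraically closed field of characteristic $p>0$. We call a positive integer \defi{round} if it has the form $cp^e$ with $1\leq c\leq p-1$ and $e\geq 0$, and for $m\geq 1$ we set
\[\up{m}=\min\{s\geq m : s\text{ is round}\}.\]
Curves are smooth, projective and connected. The \defi{gonality} of a curve $C$ is the least degree $k$ of a line bundle with two independent sections. The linear syzygies of a line bundle $L$ on $C$ are measured by the \defi{Koszul cohomology} groups $K_{j,1}(C,L)$, defined as the middle homology of
\begin{equation}\label{eq:Kj1}
\bw^{j+1}H^0(L)\lra \bw^{j}H^0(L)\oo H^0(L)\lra \bw^{j-1}H^0(L)\oo H^0(L^{2}).
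\end{equation}
If $h^0(L)\geq k+2$, a pencil of degree $k$ produces nonzero classes for $1\leq j<h^0(L)-k$ \cite[Appendix]{Gr}. One says that $L$ \defi{satisfies the gonality conjecture} if the linear syzygies stop there, that is, if $K_{h^0(L)-k,1}(C,L)=0$.

Next let $V$ be a vector space of dimension $n$, and let $K\subseteq\bw^2V$ be a subspace. The degree $q$ component $W_q(V,K)$ of the \defi{Koszul module} is the middle homology of the complex
\[K\oo\Sym^qV\lra V\oo\Sym^{q+1}V\lra\Sym^{q+2}V\]
of Koszul differentials. The pair $(V,K)$ has \defi{vanishing resonance} if $K^\perp\subseteq\bw^2V^\vee$ contains no nonzero decomposable form. This is equivalent to $W(V,K)$ having finite length, and it forces $\dim K\geq 2n-3$ \cite{PS,AFPRW1}.

\smallskip

\noindent{\bf The main ideas.} Following \cite{AFPRW1,AFPRW2}, we study $W(V,K)$ through an exact Koszul complex on the Grassmannian of rank two quotients $\Q$ of $V$. To place the syzygies of a curve in the same framework, we replace $V$ by a Picard bundle on the Jacobian. The Grassmannian then becomes the variety of pencils of large degree on $C$. After a twist by a general theta bundle, the symmetric powers of $\Q$ on this variety obey the same kind of vanishing as on an ordinary Grassmannian. A lower bound on the gonality says that certain base point conditions have no common solution, and so it yields an exact Koszul complex.

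The characteristic enters twice. If $s=cp^e$ is round, then $\Sym^{s-1}\Q$ is self-dual up to a twist, and Serre duality gives the vanishing theorems. For the converse, we observe that evaluation of a binary form of degree $s-1$ at a vector $v$ factors, by way of the trace of Frobenius, through multiplication by $v^{p^e-1}$. As a result, a class that is nonzero in degree $s-1$ survives for $p^e-1$ further degrees. This is exactly the gap left by the vanishing theorem, because the next round integer is $s+p^e$.

\medskip

\noindent{\bf The effective gonality theorem.} A nonspecial line bundle $L$ of degree $g+k-1+j$ has $h^0(L)-k=j$. Our answer to Problem~\ref{pb:gon} is as follows.

\begin{theorem}\label{thm:gon}
Let $C$ be a curve of genus $g$ and gonality $k\geq 3$, and let $j\geq 1$.
\begin{enumerate}
\item If $j\geq\up{k-2}$, then $K_{j,1}(C,L)=0$ for a general line bundle $L$ of degree $g+k-1+j$.
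\item If $j<\up{k-2}$ and $g=2k-3$, then $K_{j,1}(C,L)\neq0$ for every nonspecial line bundle $L$ of degree $g+k-1+j$.
\end{enumerate}
\end{theorem}

A general curve of genus $2k-3$ has gonality $k$, since the Brill--Noether theorem holds in all characteristics \cite{Os}. Hence the constant $k-1+\up{k-2}$ in the bound
\begin{equation}\label{eq:bound}
\deg L\geq g+k-1+\up{k-2}
\end{equation}
cannot be lowered for any pair $(k,p)$. For $m\geq 2$ we have $\up m\leq 2m-2$, with equality exactly when $m-1$ is a power of $p$. Since $g\geq 2k-3$ on every curve, the right side of \eqref{eq:bound} is smaller than $2g+k-3$ whenever $g\geq 4$.

\begin{example}
Take $k=7$ and $g=11$. We have $\up5=8$ for $p=2$, $\up5=6$ for $p=3$, and $\up5=5$ otherwise. The least degree in which a general line bundle satisfies the gonality conjecture is accordingly $25$, $23$ or $22$.
\end{example}

The case $j=k-2$, $g=2k-3$ concerns line bundles of degree $2g$. There the Euler characteristic of the Koszul complex shows that $K_{j,1}(C,L)$ has the same dimension as the space $K_{j-1,2}(C,L)$ of weight two syzygies. The Green--Lazarsfeld secant conjecture predicts that the latter vanishes for general $L$, and this is true over $\mathbb C$ by \cite{FK1}. Theorem~\ref{thm:gon} gives the following.

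\begin{corollary}\label{cor:secant}
Let $C$ have genus $g=2a+1\geq 3$ and gonality $a+2$. A general line bundle $L$ of degree $2g$ satisfies $K_{a-1,2}(C,L)=0$ if and only if $a$ is round.
\end{corollary}

\medskip

\noindent{\bf The vanishing degree of Koszul modules.} Problem~\ref{pb:kos} has a parallel answer.

\begin{theorem}\label{thm:kos}
Suppose that $(V,K)$ has vanishing resonance, where $n=\dim V\geq3$.
\begin{enumerate}
\item We have $W_q(V,K)=0$ for $q\geq\up{n-2}-1$.
\item If $\dim K=2n-3$, then $W_q(V,K)\neq0$ for $0\leq q\leq\up{n-2}-2$.
\end{enumerate}
\end{theorem}

Thus the implication ``vanishing resonance $\Rightarrow W_{n-3}(V,K)=0$'' holds precisely when $n-2$ is round, which includes the range $p\geq n-2$ of \cite{AFPRW1}. At the other extreme, the inequality $\up m\leq 2m-2$ and its equality cases recover the bound $2n-7$ of \cite{RV} and the cases where it is attained.

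\begin{example}
For $n=8$ and $p=2$ the module vanishes from degree $7=2n-9$ on, in agreement with the computation in \cite[Section~7]{RV}. For $n=10$ and $\dim K=17$, the first degree in which it vanishes is $7,8,9,13$ for $p=2,3,5,7$ respectively, and $7$ for $p\geq 11$.
\end{example}

\begin{remark}
The proofs also apply in characteristic zero, if one calls every positive integer round and reads $p^e$ as $1$. We do not claim that \eqref{eq:bound} is the exact threshold for each individual curve of genus $g>2k-3$, and we do not compute the dimensions of the nonzero groups in Theorems~\ref{thm:gon} and~\ref{thm:kos}.
\end{remark}

\noindent{\bf Related work.} Over $\mathbb C$, effective gonality theorems preceding \cite{NP} appear in \cite{Ra,FK2}. For complex curves whose varieties of pencils satisfy a linear growth condition, Aprodu found line bundles of degree $2g$ satisfying the conjecture \cite{Ap}; see also \cite{AV}. Betti numbers of general complex curves in large degree are computed in \cite{LLP}. The analogy between the Hurwitz divisor in genus $2n-3$ and the resonance divisor for $2n-3$ relations is pointed out in \cite[Section~2]{Fa}. Bopp and Schreyer \cite{BS} found experimentally that general canonical curves can have extra syzygies in small characteristic. The exceptional pairs $(g,p)$ of odd genus in their table are those with $g\leq 15$ and $(g-1)/2$ not round, but our results do not address the canonical bundle.

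\medskip

\noindent{\bf Organization.} Section~\ref{sec:prelim} reviews Grassmann bundles and symmetric products. Section~\ref{sec:trace} contains the two general arguments with Koszul complexes, including the one based on Frobenius. In Section~\ref{sec:pencils} we compute cohomology on the variety of pencils and relate it to syzygies. Theorems~\ref{thm:gon} and~\ref{thm:kos} are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Projective bundles parametrize quotients, and pullbacks are omitted from the notation. We write $D^r$ for the divided power functor, that is, for symmetric tensors. A sheaf is \defi{acyclic} if all of its cohomology groups vanish, including $H^0$.

\subsection{Grassmann bundles}\label{subsec:grass}

Let $\mc A$ be a vector bundle of rank $n\geq3$ on a smooth projective variety $P$. Let $\GG\to P$ be the bundle of rank two quotients $\mc A\to\Q$, and let $\PP=\mathbb P(\mc A)$, with $\mc R=\ker(\mc A\to\OO(1))$. Then
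\begin{equation}\label{eq:omega}
\omega_\GG=\omega_P\oo(\det\mc A)^2\oo(\det\Q)^{-n}.
\end{equation}
On the flag bundle $\FF=\mathbb P(\Q)=\mathbb P(\mc R)$ we index line bundles so that the tautological sequence is
$0\to\OO(0,1)\to\Q\to\OO(1,0)\to0$. For $a\geq b$ put $\bS_{a,b}\Q=\Sym^{a-b}\Q\oo(\det\Q)^b$. The derived direct image of $\OO(a,b)$ on $\GG$ is
\begin{equation}\label{eq:toG}
\begin{cases}
\bS_{a,b}\Q & a\geq b,\\
0 & a=b-1,\\
D^{b-a-2}\Q\oo(\det\Q)^{a+1}[-1] & a\leq b-2,
\end{cases}
\end{equation}
and its derived direct image on $\PP$ is
\begin{equation}\label{eq:toP}
\begin{cases}
(\Sym^b\mc R)(a) & b\geq0,\\
0 & 2-n\leq b\leq-1,\\
\big(D^{1-n-b}(\mc R^\vee)\oo\det\mc R^\vee\big)(a)[2-n] & b\leq 1-n.
\end{cases}
\end{equation}
Consequently, for every line bundle $\Theta$ on $P$,
\begin{equation}\label{eq:negative}
\OO(a,b)\oo\Theta\ \text{ has no sections if $b<0$, and is acyclic if $2-n\leq b<0$.}
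\end{equation}
By \eqref{eq:toG}, the same holds for $\bS_{a,b}\Q\oo\Theta$. If $a\geq b\geq0$, Kempf's vanishing theorem shows that the derived direct image of $\bS_{a,b}\Q$ on $P$ is the Schur functor $\bS_{a,b}\mc A$. We use three standard facts, valid in every characteristic.
\begin{enumerate}
\item[(S1)] There is an exact sequence $0\to\bS_{a-1,b}\Q\to\bS_{a,b}\Q\oo\Q^\vee\to\bS_{a,b-1}\Q\to0$, whose first term is omitted when $a=b$.
\item[(S2)] For $a\geq b\geq0$ and $r\in\{1,2\}$, the multiplication $\bS_{a,b}\mc A\oo\bw^r\mc A\to\bS_{a+1,b+r-1}\mc A$ is surjective, and its kernel has a filtration by Schur functors of $\mc A$ \cite[II.4.16, II.4.21]{Ja}.
\item[(S3)] Every Schur functor has a finite left resolution by direct sums of tensor products of exterior powers \cite{AB}.
\end{enumerate}

Finally, suppose that $s$ is round. By Lucas' theorem none of the numbers $\binom{s-1}{i}$, $0\leq i\leq s-1$, is divisible by $p$. Since $\Q$ has rank two, the map $D^{s-1}\Q\to\Sym^{s-1}\Q$ sending $v^{\oo(s-1)}$ to $v^{s-1}$ is therefore an isomorphism. Dualizing it, we get
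\begin{equation}\label{eq:selfdual}
(\Sym^{s-1}\Q)^\vee\simeq\Sym^{s-1}(\Q^\vee)=\Sym^{s-1}\Q\oo(\det\Q)^{1-s}.
\end{equation}

\subsection{Symmetric products}

Let $C_r$ be the variety of effective divisors of degree $r$ on a curve $C$. A line bundle $B$ on $C$ determines the tautological bundle $B^{[r]}$ on $C_r$, with fiber $H^0(B|_E)$ at $E$, and the line bundle $B^{(r)}$ obtained by descent from $B^{\boxtimes r}$. Recall that
\[\OO(x)^{(r)}=\OO(x+C_{r-1}),\qquad \det B^{[r]}=\omega_{C_r}\oo(B\oo\omega_C^{-1})^{(r)}.\]
The next two lemmas are known. Since they are usually quoted over $\mathbb C$, we include proofs. The first is a case of Deligne's K\"unneth formula \cite[\S5.5]{De}.

\begin{lemma}\label{lem:kunneth}
We have $H^i(C_r,B^{(r)})\simeq D^{r-i}H^0(B)\oo\bw^iH^1(B)$. If $H^1(B)=0$, then $\det B^{[r]}$ has no higher cohomology and its space of sections is $\bw^rH^0(B)$.
\end{lemma}

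\begin{proof}
The formula for $H^0(B^{(r)})$ holds by definition. By Serre vanishing we can choose a reduced divisor $Z$ such that $B(Z)^{(r')}$ has no higher cohomology for $r'\leq r$. The divisors $x+C_{r-1}$ with $x\in Z$ meet transversally, and their $i$-fold intersections are copies of $C_{r-i}$. The restrictions of $B(Z)^{(r)}$ to these intersections form a right resolution of $B^{(r)}$. Its global sections
\[D^{r-i}H^0(B(Z))\oo\bw^iH^0(B(Z)|_Z)\]
form the divided power Koszul complex of the map $H^0(B(Z))\to H^0(B(Z)|_Z)$. This map has kernel $H^0(B)$ and cokernel $H^1(B)$, which proves the first claim. If $H^1(B)=0$, Serre duality now shows that $\det B^{[r]}$ has no higher cohomology and that $h^0(\det B^{[r]})=\binom{h^0(B)}{r}$. The natural map from $\bw^rH^0(B)$ is injective, as one sees by pulling back to $C^r$, so it is an isomorphism.
\end{proof}

If $d$ is smaller than the gonality of $C$, then $H^0(\omega_C)\oo\OO_{C_d}\to\omega_C^{[d]}$ is surjective. We denote its kernel by $\mc M$. This bundle has rank $g-d$ and determinant $\omega_{C_d}^{-1}$. The following description of syzygies is due to Voisin \cite{Vo} and Ein--Lazarsfeld \cite{EL}.

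\begin{lemma}\label{lem:voisin}
Let $d\geq 1$ be smaller than the gonality of $C$, and let $L$ be nonspecial and globally generated, with $h^0(L)=d+j+1$. Then $H^1(C_d,\mc M\oo\det L^{[d]})\simeq K_{j,1}(C,L)^\vee$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:kunneth}, the left side is the cokernel of
\[H^0(\omega_C)\oo\bw^dH^0(L)\lra H^0(\omega_C^{[d]}\oo\det L^{[d]}).\]
Let $M_L$ be the kernel of $H^0(L)\oo\OO_C\to L$. The pullback of $\det L^{[d]}$ to the universal divisor $C\times C_{d-1}$ restricts to $\det L(-x)^{[d-1]}$ on $\{x\}\times C_{d-1}$, and $L(-x)$ is nonspecial. By Lemma~\ref{lem:kunneth}, its direct image on $C$ is the last term of
\[0\lra\bw^dM_L\lra\bw^dH^0(L)\oo\OO_C\lra\bw^{d-1}M_L\oo L\lra0.\]
So our cokernel is the kernel of $H^1(\omega_C\oo\bw^dM_L)\to H^1(\omega_C)\oo\bw^dH^0(L)$. Since $\bw^dM_L^\vee\simeq\bw^jM_L\oo L$, its dual is the cokernel of $\bw^{j+1}H^0(L)\to H^0(\bw^jM_L\oo L)$, which is $K_{j,1}(C,L)$.
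\end{proof}

\section{Koszul complexes and the trace of Frobenius}\label{sec:trace}

We keep the notation of Section~\ref{subsec:grass} and set $N=\dim\GG$. A map of vector bundles $\mc V\to\OO_\GG$ defines a Koszul complex $\bw^\bullet\mc V$. For a vector bundle $\mc E$ on $\GG$ we write
\[\mc H_t(\mc V;\mc E)=\text{the $t$-th homology of the complex }H^0(\GG,\mc E\oo\bw^\bullet\mc V).\]
This is functorial in $\mc E$, and $\mc H_0(\mc V;\mc E)$ is a quotient of $H^0(\mc E)$. A bundle has \defi{no intermediate cohomology} if its cohomology vanishes in degrees $1,\dots,N-1$. The next lemma is the mechanism behind the vanishing theorems of \cite{AFPRW1,AFPRW2}.

\begin{lemma}\label{lem:delta}
If $\mc V\to\OO_\GG$ is surjective, then there is a map $\delta$, natural in $\mc E$, from $\mc H_0(\mc V;\mc E)$ to the homology in degree $N+1$ of the complex $H^N(\GG,\mc E\oo\bw^\bullet\mc V)$. It is injective if the bundles $\mc E\oo\bw^t\mc V$ have no intermediate cohomology.
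\end{lemma}

\begin{proof}
The complex $\mc E\oo\bw^\bullet\mc V$ is exact, so it breaks into short exact sequences $0\to\mc Z_t\to\mc E\oo\bw^t\mc V\to\mc Z_{t-1}\to0$ with $\mc Z_0=\mc E$. Let $\delta$ be the composite of the connecting maps
\[\mc H_0(\mc V;\mc E)\hookrightarrow H^1(\mc Z_1)\lra\cdots\lra H^N(\mc Z_N).\]
These are all injective in the absence of intermediate cohomology. The image of $\delta$ lies in the kernel of $H^N(\mc Z_N)\to H^N(\mc E\oo\bw^N\mc V)$. As $H^N$ is right exact, this kernel is the stated homology group.
\end{proof}

Let $\mc N$ be a line bundle on $\GG$ and let $v\neq0$ be a section of $\Q\oo\mc N$. We denote by
\[\epsilon_v^{(i)}:\Sym^i\Q\lra(\det\Q\oo\mc N)^i\]
the $i$-th symmetric power of the map $u\mapsto v\wedge u$.

\begin{lemma}\label{lem:trace}
If $s=cp^e$, then $\epsilon_v^{(s-1)}=\psi\circ v^{p^e-1}$ for a map of vector bundles
\[\psi:\Sym^{s+p^e-2}\Q\oo\mc N^{p^e-1}\lra(\det\Q\oo\mc N)^{s-1},\]
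where $v^{p^e-1}$ denotes multiplication in the symmetric algebra.
\end{lemma}

\begin{proof}
Put $r=p^e$, and let $F$ be the $e$-th iterate of the absolute Frobenius of $\GG$. In a local frame $x,y$ of $\Q$, define
\[\tau:\Sym^{(c+1)r-2}\Q\lra F^*(\Sym^{c-1}\Q)\oo(\det\Q)^{r-1}\]
by
\[\tau\big(x^{ir+r-1}y^{lr+r-1}\big)=F^*(x^iy^l)\oo(x\wedge y)^{r-1}\quad\text{for }i+l=c-1,\]
and by sending all other monomials to zero. This is the trace of Frobenius for the projective line: it is Serre dual to the Frobenius map from $H^1(\mathbb P^1,\OO(-c-1))$ to $H^1(\mathbb P^1,\OO(-(c+1)r))$, which raises $x^{-i-1}y^{-l-1}$ to the $r$-th power. It is therefore $\GL_2$-equivariant, and $\tau$ does not depend on the frame.

Let $\psi$ be the composite of $\tau$ with $F^*\epsilon_v^{(c-1)}$, twisted appropriately. It suffices to check the identity on the dense open set where $v\neq0$. There we may locally trivialize $\mc N$ and choose the frame so that $x=v$. Both sides then send a form $w$ of degree $s-1$ to $(x\wedge y)^{s-1}$ times the coefficient of $y^{s-1}$ in $w$.
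\end{proof}

\begin{proposition}\label{prop:survive}
Suppose that $\mc V\to\OO_\GG$ is surjective and that $\mc V$ has rank $N+1$, and set $\Omega=\omega_\GG\oo\det\mc V^\vee$. Let $s=cp^e$ be round, let $\Theta,\mc N$ be line bundles, and let $\theta\in H^0(\Theta)$ and $v\in H^0(\Q\oo\mc N)$. Put
\[\begin{aligned}
\mc E&=\Sym^{s-1}\Q\oo\Theta\oo\mc N^{s-1},\\
\mc E'&=\Sym^{s+p^e-2}\Q\oo(\det\Q)^{1-s}\oo\Theta^{-1}\oo\mc N^{p^e-s}\oo\Omega.
\end{aligned}\]
If the bundles $\mc E\oo\bw^t\mc V$ have no intermediate cohomology, and $\theta v^{s-1}$ is nonzero in $\mc H_0(\mc V;\mc E)$, then $\mc H_0(\mc V;\mc E')\neq0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:delta}, $\delta(\theta v^{s-1})$ is a nonzero element of $H^N(\mc E\oo\det\mc V)$. Serre duality provides a map $w:\mc E\to\Omega$ taking it to a nonzero element of $H^N(\omega_\GG)$. By naturality of $\delta$, the section $w(\theta v^{s-1})$ is nonzero in $\mc H_0(\mc V;\Omega)$.

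Using \eqref{eq:selfdual}, we view $w$ as a section of $\Sym^{s-1}\Q\oo(\det\Q\oo\mc N)^{1-s}\oo\Theta^{-1}\oo\Omega$. Under this identification, pairing with $v^{s-1}$ is the map $\epsilon^{(s-1)}_v$. Lemma~\ref{lem:trace} gives
\[w(\theta v^{s-1})=\theta\cdot\epsilon_v^{(s-1)}(w)=\theta\cdot\psi(v^{p^e-1}w).\]
Here $v^{p^e-1}w$ is a section of $\mc E'$, and $\theta\cdot\psi$ defines a map of bundles $\mc E'\to\Omega$. The induced map $\mc H_0(\mc V;\mc E')\to\mc H_0(\mc V;\Omega)$ is thus nonzero.
\end{proof}

\section{Cohomology on the variety of pencils}\label{sec:pencils}

Let $C$ be a curve of genus $g\geq2$, fix $m\geq2g+1$, and let $P=\Pic^m(C)$. Choose a Poincar\'e bundle $\mc L$ on $C\times P$ that is trivial over one point of $C$, so that all its restrictions $\mc L_x$ to $\{x\}\times P$ lie in $\Pic^0(P)$. For $\zeta=\OO(\sum n_xx)$ put $\mc L_\zeta=\bigotimes\mc L_x^{n_x}$. By autoduality of the Jacobian, $\zeta\mapsto\mc L_\zeta$ is an isomorphism $\Pic^z(C)\to\Pic^0(P)$ for each $z$.

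We apply Section~\ref{subsec:grass} to the dual Picard bundle
\[\mc A=(\pr_{P*}\mc L)^\vee,\qquad n=m-g+1,\qquad N=g+2n-4.\]
Then $\GG$ parametrizes pencils of degree $m$ on $C$, and $\PP=C_m$. The universal divisor on $C\times C_m$ has class $\mc L\oo\OO(1)$, so
\begin{equation}\label{eq:zeta}
\zeta^{(m)}=\OO(\deg\zeta)\oo\mc L_\zeta.
\end{equation}
The line bundle $\det\mc A$ is a principal polarization \cite{Ma}. By a \defi{theta bundle} we mean a line bundle $\Theta=\det\mc A\oo\eta$ with $\eta\in\Pic^0(P)$. It has $h^0=1$ and no higher cohomology. A statement holds for \defi{general} $\Theta$ if it holds for $\eta$ in a dense open set, which may depend on all the other data. Each argument below involves only finitely many translates of $\Theta$ and of $\Theta^{-1}\oo(\det\mc A)^2$, and these are general when $\Theta$ is. We denote any such translate by $\Theta'$.

Evaluation at $x\in C$ gives a map $\mc L_x^{-1}\to\mc A$, and hence a section $v_x$ of $\Q\oo\mc L_x$. It vanishes exactly at the pencils with a base point at $x$. For a finite set $Z\subset C$ we obtain a map
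\[\mc V_Z=\mc B_Z\oo\Q^\vee\lra\OO_\GG,\qquad\text{where }\mc B_Z=\bigoplus_{x\in Z}\mc L_x^{-1}.\]
The bundle $\bw^t\mc V_Z$ is a direct sum of bundles
\begin{equation}\label{eq:summands}
(\Q^\vee)^{\oo u}\oo(\det\Q)^{-w}\oo\eta,\qquad u+2w=t,\quad 0\leq u\leq|Z|,\quad w\geq 0,\quad\eta\in\Pic^0(P).
\end{equation}

\subsection{Vanishing and generation}

The first lemma is in the spirit of the continuous global generation of Pareschi and Popa \cite{PP}.

\begin{lemma}\label{lem:positive}
Let $\Theta$ be any theta bundle and let $a\geq b\geq0$.
\begin{enumerate}
\item The bundle $\bS_{a,b}\Q\oo\Theta$ has no higher cohomology.
\item If $r\in\{1,2\}$ and $U\subseteq C^r$ is a dense open set, then $H^0(\bS_{a+1,b+r-1}\Q\oo\Theta)$ is spanned by the subspaces
\[(v_{x_1}\wedge\cdots\wedge v_{x_r})\cdot H^0\big(\bS_{a,b}\Q\oo\Theta\oo\mc L_{x_1}^{-1}\oo\cdots\oo\mc L_{x_r}^{-1}\big),\qquad(x_1,\dots,x_r)\in U.\]
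\end{enumerate}
\end{lemma}

\begin{proof}
Call a bundle $\mc F$ on $P$ \emph{positive} if $\mc F\oo\eta$ has no higher cohomology for all $\eta\in\Pic^0(P)$. Let $\mc F$ be positive and let $r\geq1$. The line bundle $\det\mc L^{[r]}$ on $C_r\times P$ has derived direct image $\bw^r\mc A^\vee$ on $P$, by Lemma~\ref{lem:kunneth}. Its restriction over a point $x_1+\cdots+x_r$ of $C_r$ is $\bigotimes\mc L_{x_i}\in\Pic^0(P)$. By base change, the derived direct image of $\mc F^\vee\oo\det\mc L^{[r]}$ on $C_r$ is $\mc W[-g]$ for a vector bundle $\mc W$. Serre duality on $P$ gives
\[H^i(P,\mc F\oo\bw^r\mc A)^\vee=H^{g-i}(P,\mc F^\vee\oo\bw^r\mc A^\vee)=H^{-i}(C_r,\mc W).\]
This vanishes for $i>0$. As the same applies to $\mc F\oo\eta$, the bundle $\mc F\oo\bw^r\mc A$ is positive. Moreover, evaluation of sections of $\mc W$ at a reduced divisor $x_1+\cdots+x_r$ is dual to the map
\[H^0\big(\mc F\oo\textstyle\bigotimes\mc L_{x_i}^{-1}\big)\lra H^0(\mc F\oo\bw^r\mc A)\]
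given by $v_{x_1}\wedge\cdots\wedge v_{x_r}$. A section of $\mc W$ vanishing on a dense set is zero, so the images of these maps for $(x_i)\in U$ span the target.

By induction and (S3), $\bS_\lambda\mc A\oo\Theta$ is positive for every partition $\lambda$. This proves (1). It also shows that the map in (S2), twisted by $\Theta$, is surjective on global sections. Taking $\mc F=\bS_{a,b}\mc A\oo\Theta$ proves (2).
\end{proof}

The next lemma extends the range of acyclicity in \eqref{eq:negative}. Its proof compares the two projections from a product of symmetric products, a technique also used in \cite{NP}.

\begin{lemma}\label{lem:acyclic}
Suppose that $a+b>-2n$, and that one of the following holds:
\begin{enumerate}
\item $b<0$ and $a-b\leq m-2$;
\item $b\geq0$, $a+b<0$ and $b-a\leq m$.
\end{enumerate}
Then $\OO(a,b)\oo\Theta$ is acyclic on $\FF$ for general $\Theta$.
\end{lemma}

\begin{proof}
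(1) By \eqref{eq:toP} we may assume that $l=1-n-b\geq0$. Since $\det\mc R^\vee=(\det\mc A)^{-1}(1)$, formulas \eqref{eq:toP} and \eqref{eq:zeta} reduce us to proving that $D^l(\mc R^\vee(1))\oo\zeta^{(m)}$ is acyclic on $C_m$, for a general line bundle $\zeta$ of degree $z=a+1-l=a+b+n$. The sequence $0\to\OO\to\mc A^\vee(1)\to\mc R^\vee(1)\to0$ filters $D^i(\mc A^\vee(1))$ with factors $D^{i'}(\mc R^\vee(1))$, one for each $0\leq i'\leq i$. By induction, it is enough to show that
\[D^i(\mc A^\vee(1))\oo\zeta^{(m)}\quad\text{is acyclic for }0\leq i\leq l.\]

Let $\mc I$ be the line bundle of the incidence divisor on $C_m\times C_i$. It restricts to $\OO(E)^{(i)}$ over $E\in C_m$, and to $\OO(E')^{(m)}$ over $E'\in C_i$. By Lemma~\ref{lem:kunneth}, its derived direct image on $C_m$ is $D^i(\mc A^\vee(1))$. We must therefore prove that $\mc I\oo\zeta^{(m)}$ is acyclic. Projecting to $C_i$ instead, it suffices to prove that $\zeta(E')^{(m)}$ is acyclic for every $E'\in C_i$.

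The line bundles $\zeta$ for which some $\zeta(E')$ is effective form the image of $C_{z+i}\times C_i$, or the empty set if $z+i<0$. This locus has dimension at most
\[z+2l=a-b-n+2\leq m-n=g-1.\]
So for general $\zeta$ we have $H^0(\zeta(E'))=0$ for all $E'$. Then $h^1(\zeta(E'))=g-1-z-i<g-1+n=m$, because $z>-n$. Lemma~\ref{lem:kunneth} now shows that $\zeta(E')^{(m)}$ is acyclic.

(2) Consider the weights $a'\geq b'$ with $a'+b'=a+b$ and $a'-b'\leq m-2$. They have $b'<0$, so $\bS_{a',b'}\Q\oo\Theta$ is acyclic by (1). The $\GL_2$-module $\bS_{a',b'}$ contains the simple module of highest weight $(a',b')$ once, and its other composition factors have lower weights. By induction on $a'-b'$, the bundles attached to all these simple modules are acyclic after twisting by $\Theta$. Since $a<b$, formula \eqref{eq:toG} shows that the direct image of $\OO(a,b)$ on $\GG$ is zero, or a shift of a bundle filtered by them.
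\end{proof}

\begin{corollary}\label{cor:acm}
Let $s$ be round, let $|Z|\leq m-s-1$, and let $b\in\mathbb Z$. For general $\Theta$ and all $t$, the bundle $\Sym^{s-1}\Q\oo(\det\Q)^b\oo\Theta\oo\bw^t\mc V_Z$ has no intermediate cohomology.
\end{corollary}

\begin{proof}
By \eqref{eq:summands}, it suffices to treat the bundles
\[\Sym^{s-1}\Q\oo(\Q^\vee)^{\oo u}\oo(\det\Q)^{w}\oo\Theta',\qquad u\leq m-s-1,\quad w\in\mathbb Z.\]
Define the degree of such a bundle to be $f=s-1-u+2w$. By \eqref{eq:omega} and \eqref{eq:selfdual}, its Serre dual is a bundle of the same form, of degree $-2n-f$. We may thus assume $f\geq-n$. By (S1), the bundle is filtered by bundles $\bS_{a',b'}\Q\oo\Theta'$ with $a'+b'=f$ and $a'-b'\leq s-1+u\leq m-2$. These have no higher cohomology, by Lemma~\ref{lem:positive}(1) if $b'\geq0$, and by Lemma~\ref{lem:acyclic}(1) if $b'<0$.
\end{proof}

\subsection{Imposing base points}

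Let $Z\subset C$ consist of $m-d$ points, where $1\leq d\leq m$, and embed $C_d$ in $C_m$ by $E\mapsto E+Z$. The image is the zero scheme of $\mc B_Z\to\OO(1)$, and has the expected codimension. On $C_d$, the map $\mc B_Z\to\mc A$ therefore takes values in $\mc R$. For $b\geq0$ it defines a complex on $C_d$, in homological degrees $b,\dots,0$:
\[\mc C^{(b)}:\quad\bw^b\mc B_Z\lra\cdots\lra\mc B_Z\oo\Sym^{b-1}\mc R\lra\Sym^b\mc R.\]

\begin{proposition}\label{prop:compare}
If $0\leq b\leq a\leq n-2$ and $\Theta$ is general, then
\[\mc H_t(\mc V_Z;\bS_{a,b}\Q\oo\Theta)\simeq\mathbb H^{-t}\big(C_d,\mc C^{(b)}(a)\oo\Theta\big).\]
In particular, the left side vanishes for $t>b$. For $b=t=0$, the isomorphism is given by restricting sections of $\OO(a)\oo\Theta$ from $C_m$ to $C_d$.
\end{proposition}

\begin{proof}
On $\FF$ there is an exact sequence
\[0\lra\mc V'=\mc B_Z(-1,0)\lra\mc V_Z\lra\mc V''=\mc B_Z(0,-1)\lra0.\]
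The Koszul complex $\bw^\bullet\mc V'$ resolves the structure sheaf of the preimage $\FF'\subseteq\FF$ of $C_d$. On $\FF'$, the map $\mc V_Z\to\OO$ factors through $\mc V''$. Filter $\mc K_\bullet=\bw^\bullet\mc V_Z$ by the subcomplexes $\mc K^{\leq r}_\bullet$ spanned by products with at most $r$ factors outside $\mc V'$. The $r$-th graded piece is $\bw^{\bullet-r}\mc V'\oo\bw^r\mc V''$, which resolves $\bw^r\mc V''|_{\FF'}$ placed in degree $r$. Hence the natural map
\[\mc K^{\leq b}_\bullet\lra\big[\bw^b\mc V''\lra\cdots\lra\mc V''\lra\OO\big]\big|_{\FF'}\]
is a quasi-isomorphism. After a twist by $\OO(a,b)$, the target has derived direct image $\mc C^{(b)}(a)$ on $C_d$, by \eqref{eq:toP}. It remains to show that each bundle
\[\mc T_t=\mc K^{\leq b}_t(a,b)\oo\Theta\]
has no higher cohomology, and has the same global sections as $\mc K_t(a,b)\oo\Theta$.

The quotient of $\mc K_t(a,b)\oo\Theta$ by $\mc T_t$ is filtered by line bundles $\OO(a',b')\oo\Theta'$ with $b-t\leq b'<0$. By \eqref{eq:negative} it has no sections, which proves the second assertion.

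Suppose that $t\leq a+b$. Then $b-t\geq-a\geq2-n$, so this quotient is acyclic, and $\mc T_t$ has the cohomology of $\bS_{a,b}\Q\oo\Theta\oo\bw^t\mc V_Z$ on $\GG$. By \eqref{eq:summands} and (S1), the latter is filtered by bundles $\bS_{a',b'}\Q\oo\Theta'$ with $b'\geq b-t\geq 2-n$. They have no higher cohomology, by \eqref{eq:negative} and Lemma~\ref{lem:positive}(1).

Suppose that $t>a+b$. Then $\mc T_t$ is filtered by line bundles $\OO(a',b')\oo\Theta'$ with $0\leq b'\leq b$, $a'\geq a-m$ and $a'+b'=a+b-t<0$. They satisfy $a'+b'\geq-m>-2n$ and $b'-a'\leq m$, so they are acyclic by Lemma~\ref{lem:acyclic}(2).
\end{proof}

\begin{corollary}\label{cor:syz}
Suppose that $d$ is smaller than the gonality of $C$, and let $1\leq j\leq n-2$. There is an isomorphism $\Theta\mapsto L$ from the variety of theta bundles to $\Pic^{g+d+j}(C)$ such that, for general $\Theta$,
\[\mc H_0(\mc V_Z;\bS_{j,1}\Q\oo\Theta)\simeq K_{j,1}(C,L)^\vee.\]
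\end{corollary}

\begin{proof}
Let $\mc D\subset C\times C_d$ be the universal divisor. By the assumption on $d$ and Serre duality, the direct images of $\OO(\mc D)$ on $C_d$ are $\OO$ and $\mc M^\vee$. Pushing forward $0\to\OO(\mc D)\to\OO(\mc D+Z)\to\OO(\mc D+Z)|_Z\to0$ gives
\[0\lra\OO\lra\mc A^\vee(1)\lra\mc B_Z^\vee(1)\lra\mc M^\vee\lra0,\]
and therefore an exact sequence $0\to\mc M(1)\to\mc B_Z\to\mc R\to0$ on $C_d$. By Proposition~\ref{prop:compare},
\[\mc H_0(\mc V_Z;\bS_{j,1}\Q\oo\Theta)\simeq H^1\big(C_d,\mc M\oo\OO(j+1)\oo\Theta\big).\]
Taking determinants in the same sequence gives $\det\mc A|_{C_d}=\omega_{C_d}\oo\OO(d+1-g)\oo\det\mc B_Z$. Write $\Theta=\det\mc A\oo\eta$, and let $\zeta$ be the line bundle of degree $j+d+2-g$ with $\mc L_\zeta=\det\mc B_Z\oo\eta$. By \eqref{eq:zeta}, we have on $C_d$
\[\OO(j+1)\oo\Theta=\omega_{C_d}\oo\zeta^{(d)}=\det L^{[d]},\qquad\text{where }L=\omega_C\oo\zeta.\]
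The degree of $L$ is $g+d+j\geq g+2$. For general $\Theta$ it is thus nonspecial and globally generated, with $h^0(L)=d+j+1$, and Lemma~\ref{lem:voisin} applies.
\end{proof}

\section{Vanishing thresholds}\label{sec:proofs}

We begin with Koszul modules, where the argument appears in its simplest form.

\begin{proof}[Proof of Theorem~\ref{thm:kos}]
Apply Section~\ref{subsec:grass} with $P$ a point and $\mc A=V$, so that $N=2n-4$. Vanishing resonance means that $\mc V=K\oo(\det\Q)^{-1}\to\OO_\GG$ is surjective. By \eqref{eq:toG} and \eqref{eq:toP}, the space $H^0(\bS_{q+1,1}\Q)=H^0(\PP,\mc R(q+1))$ is the kernel of $V\oo\Sym^{q+1}V\to\Sym^{q+2}V$. As in \cite{AFPRW1}, it follows that
\[W_q(V,K)=\mc H_0(\mc V;\bS_{q+1,1}\Q).\]
By (S2), for $a\geq b\geq0$ we have
\begin{equation}\label{eq:mono}
\mc H_0(\mc V;\bS_{a,b}\Q)=0\quad\Longrightarrow\quad\mc H_0(\mc V;\bS_{a+1,b}\Q)=\mc H_0(\mc V;\bS_{a+1,b+1}\Q)=0.
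\end{equation}
We also note that if $s\leq n-2$ is round, then $\Sym^{s-1}\Q\oo(\det\Q)^b$ has no intermediate cohomology for any $b$. For $b\geq2-n$ this follows from Kempf vanishing and \eqref{eq:negative}. For $b\leq1-n$, the Serre dual is by \eqref{eq:selfdual} a bundle of the same form, with $b$ replaced by $1-s-n-b\geq-s\geq2-n$.

(1) Let $s=\up{n-2}$. By \eqref{eq:mono} it suffices to prove that $W_{s-1}(V,K)=0$. Choose a surjection $V'\to V$ with $\dim V'=s+2$, and let $K'\subseteq\bw^2V'$ be the preimage of $K$. Then $K'^\perp=K^\perp$, and $W(V',K')$ surjects onto $W(V,K)$. So we may assume $n=s+2$. A general subspace of $K$ of dimension $N+1$ still has no common zero on $\GG$, and its Koszul module surjects onto $W(V,K)$. So we may also assume $\dim K=2n-3$. Lemma~\ref{lem:delta} now embeds $W_{s-1}(V,K)$ in
\[H^N\big(\bS_{s,1}\Q\oo(\det\Q)^{3-2n}\big)\simeq H^0\big(\Sym^{s-1}\Q\oo(\det\Q)^{-1}\big)^\vee=0.\]

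(2) There is nothing to prove for $n=3$. For $n\geq4$ let $s=cp^e$ be the largest round integer smaller than $n-2$, so that $s'=s+p^e=\up{n-2}$. By \eqref{eq:negative} we have $\mc H_0(\mc V;\Sym^{s-1}\Q)=\Sym^{s-1}V$. We can therefore apply Proposition~\ref{prop:survive} with $\Theta=\mc N=\OO$, $\theta=1$, and any nonzero $v\in V$. Since $\Omega=(\det\Q)^{n-3}$, we obtain
\[\mc H_0\big(\mc V;\Sym^{s'-2}\Q\oo(\det\Q)^{n-2-s}\big)\neq0.\]
As $n-2-s\geq1$, it follows from \eqref{eq:mono} that $W_q(V,K)\neq0$ for $0\leq q\leq s'-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gon}]
Put $d=k-1$. We use the notation of Section~\ref{sec:pencils}, with $m$ sufficiently large in terms of $g,k,j,p$, and we fix a set $Z$ of $m-d$ points of $C$. Call a pair $a\geq b\geq0$ \emph{null} if $\mc H_0(\mc V_Z;\bS_{a,b}\Q\oo\Theta)=0$ for general $\Theta$. By Corollary~\ref{cor:syz}, the pair $(j,1)$ is null if and only if $K_{j,1}(C,L)=0$ for general $L$ of degree $g+k-1+j$. The analogue of \eqref{eq:mono} is
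\begin{equation}\label{eq:null}
(a,b)\text{ is null}\quad\Longrightarrow\quad(a+1,b)\text{ and }(a+1,b+1)\text{ are null}.
\end{equation}
Indeed, let $U_0$ be a dense open set of theta bundles on which the group for $(a,b)$ vanishes, and let $r\in\{1,2\}$. For general $\Theta$, the open set of $(x_i)\in C^r$ with $\Theta\oo\bigotimes\mc L_{x_i}^{-1}\in U_0$ is nonempty. Now \eqref{eq:null} follows from Lemma~\ref{lem:positive}(2).

\smallskip

(1) Let $s=\up{d-1}$. By \eqref{eq:null} it suffices to show that $(s,1)$ is null. Write $Z=Z'\sqcup Z''$ with $|Z'|=m-s-1$ and $|Z''|=s+1-d$, and choose a set $Y$ of $s+2$ points disjoint from $Z$. The sections $v_x\wedge v_y$ define a map
\[\mc U=\bigoplus_{x\in Z'',\ y\in Y}(\det\Q\oo\mc L_x\oo\mc L_y)^{-1}\lra\OO_\GG.\]
The rank of $\mc U$ does not depend on $m$. Let $\mc V=\mc V_{Z'}\oplus\mc U$ and $\mc E=\bS_{s,1}\Q\oo\Theta$. On the summand of $\mc U$ indexed by $(x,y)$, the map to $\OO_\GG$ factors through $\mc L_x^{-1}\oo\Q^\vee$. Hence $\mc V\to\OO_\GG$ factors through $\mc V_Z$, and it is enough to prove that $\mc H_0(\mc V;\mc E)=0$.

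We first check that $\mc V\to\OO_\GG$ is surjective. Suppose that it vanishes at some pencil. Then all points of $Z'$ are base points. Some $x\in Z''$ is not a base point, since otherwise removing $Z$ would leave a pencil of degree $d<k$. The member of the pencil through $x$ contains every $y\in Y$, because $v_x\wedge v_y=0$ there. It then contains $|Z'|+|Y|=m+1$ points, which is impossible.

By Corollary~\ref{cor:acm}, the bundles $\mc E\oo\bw^t\mc V$ have no intermediate cohomology. By Lemma~\ref{lem:delta}, it remains to prove that $H^N(\mc E\oo\bw^\bullet\mc V)$ is exact in degree $N+1$. This is the total complex of a double complex with terms $H^N(\mc E\oo\bw^i\mc U\oo\bw^t\mc V_{Z'})$. So it suffices to show, for each $i$ and each line bundle summand $(\det\Q)^{-i}\oo\eta$ of $\bw^i\mc U$, that
\begin{equation}\label{eq:column}
H^N\big(\mc E\oo(\det\Q)^{-i}\oo\eta\oo\bw^\bullet\mc V_{Z'}\big)\quad\text{is exact in degree }N+1-i.
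\end{equation}
Put $\beta=|Z'|=n+g-s-2$. The Koszul complex of $\mc V_{Z'}$ is self-dual, with
\[\big(\bw^t\mc V_{Z'}\big)^\vee=\bw^{2\beta-t}\mc V_{Z'}\oo(\det\Q)^\beta\oo(\det\mc B_{Z'})^{-2}.\]
By \eqref{eq:selfdual} we have $\mc E^\vee=\Sym^{s-1}\Q\oo(\det\Q)^{-s}\oo\Theta^{-1}$. Serre duality and \eqref{eq:omega} now identify the dual of the homology group in \eqref{eq:column} with
\[\mc H_t\big(\mc V_{Z'};\bS_{b+s-1,b}\Q\oo\Theta'\big),\]
where
\[b=-s+i+\beta-n=g-2s-2+i,\qquad t=2\beta-(N+1-i)=g-2s-1+i.\]
Thus $t=b+1$. If $b\geq0$, the group vanishes by Proposition~\ref{prop:compare} applied to $Z'$. Its hypothesis $b+s-1\leq n-2$ holds for large $m$, because $i$ is bounded by the rank of $\mc U$. If $b<0$, the whole complex of global sections is zero, by \eqref{eq:summands}, (S1) and \eqref{eq:negative}. This proves \eqref{eq:column}, and with it (1).

\smallskip

(2) Now $g=2d-1$, and we may assume $k\geq4$. The map $\mc V_Z\to\OO_\GG$ is surjective because $C$ has no pencil of degree $d$. The rank of $\mc V_Z$ is $2(m-d)=N+1$, and
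\[\Omega=\omega_\GG\oo\det\mc V_Z^\vee=(\det\Q)^{d-2}\oo(\det\mc A)^2\oo(\det\mc B_Z)^{-2}.\]
Let $s=cp^e$ be the largest round integer smaller than $d-1$, so that $s'=s+p^e=\up{k-2}$. Fix $x\notin Z$, and let $\theta\neq0$ be a section of a general theta bundle $\Theta$. We apply Proposition~\ref{prop:survive} with $\mc N=\mc L_x$ and $v=v_x$.

The hypothesis on intermediate cohomology holds by Corollary~\ref{cor:acm}, since $|Z|=m-d\leq m-s-1$. For the other hypothesis we use Proposition~\ref{prop:compare} with $b=0$. The case $a=0$ shows that $\theta$ restricts to a nonzero section on $C_d$. The section of $\OO(1)\oo\mc L_x$ defined by $v_x$ vanishes on $C_d$ only along $x+C_{d-1}$. So $\theta v_x^{s-1}$ has nonzero restriction to $C_d$, and the case $a=s-1$ shows that its class in $\mc H_0$ is nonzero. Proposition~\ref{prop:survive} therefore gives
\[\mc H_0\big(\mc V_Z;\Sym^{s'-2}\Q\oo(\det\Q)^{b}\oo\Theta'\big)\neq0,\qquad b=d-1-s\geq1,\]
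for general $\Theta'$. Hence $(s'-2+b,b)$ is not null. By \eqref{eq:null}, neither is $(j,1)$ for any $1\leq j\leq s'-1$.

Over the locus of nonspecial line bundles of degree $g+k-1+j$, the terms of \eqref{eq:Kj1} form vector bundles. The condition $K_{j,1}(C,L)=0$ is therefore open on this irreducible locus. We have shown that it does not hold on a dense open set, so it holds nowhere.
\end{proof}

\end{document}
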